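\documentclass[a4paper,10pt,oneside,reqno]{amsart}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{geometry}
\usepackage{hyperref}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[subsection]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{corol}[thm]{Corollary}
\newtheorem{conj}[thm]{Conjecture}
\theoremstyle{definition}
\newtheorem{defi}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rque}[thm]{Remark}

\newcommand{\Gh}{\widehat{G}}
\newcommand{\LG}{{}^{L}G}
\newcommand{\A}{\mathbb{A}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cZ}{\mathcal{Z}}
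\newcommand{\fM}{\mathfrak{M}}
\newcommand{\bb}{\mathbf{b}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\ad}{\mathrm{ad}}
\newcommand{\basic}{\mathrm{basic}}
\DeclareMathOperator{\Bun}{Bun}
\DeclareMathOperator{\Par}{Par}
\DeclareMathOperator{\Perf}{Perf}
\DeclareMathOperator{\Rep}{Rep}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\Irr}{Irr}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\loc}{loc}

\title{The multiplicity formula at supercuspidal places over function fields}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\textbf{Abstract.} Let $G$ be a connected reductive group over a global function field. The multiplicity formula of Arthur and Kottwitz predicts how the multiplicity of a cuspidal automorphic representation changes when its local components move in their $L$-packets and $G$ moves among its extended pure inner forms. We prove a formula of this kind at the places where the local $L$-parameter is supercuspidal, for every $G$ and including the endoscopic case. The local terms are defined by the Hecke operators of Fargues--Scholze. The other places contribute a representation of the global centralizer, which does not depend on the member of the packet and which we do not compute. We deduce a global Jacquet--Langlands transfer between arbitrary inner forms of $G$, extended pure or not, for representations with supercuspidal parameters at the places where the two forms differ. For stable parameters we show that all members of the packet are automorphic as soon as one is, and we determine the ratios of their multiplicities. The proof uses Li-Huerta's global version of $\Bun_G$ and no trace formula.

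\tableofcontents

\section{Introduction}

\subsection{Motivation and main results}
Let $F$ be a global function field with ring of ad\`eles $\A$, and let $G$ be a connected reductive group over $F$. V.~Lafforgue \cite{Laf18} decomposes the space of cusp forms on $G$ according to parameters $\sigma\colon W_F\to\LG$. His theorem does not say which representations with parameter $\sigma$ are automorphic. The expected answer involves the centralizer $S_\sigma\subset\Gh$ of $\sigma$ and the centralizers $S_{\phi_v}$ of its localizations $\phi_v$.

\begin{conj}[Multiplicity formula, \cite{Kot84,Art89,Kal18}]\label{conj:mult}
Let $\pi$ be an irreducible tempered representation of the adelic points of an inner form of $G$, suitably rigidified. Let $\rho_v$ be the representation of $S_{\phi_v}$ (or of a cover of it) attached to $\pi_v$ by the refined local Langlands correspondence. Then the cuspidal multiplicity of $\pi$ is
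\[
m(\pi)=\sum_\sigma\dim\Big(\bigotimes_v\rho_v\Big)^{S_\sigma},
\]
where $\sigma$ runs over the elliptic parameters with localizations $\phi_v$.
\end{conj}

Dillery and Eteve \cite{DE26} extend the spectral action of Fargues--Scholze \cite{FS} so that Hecke operators pass between all inner forms of a group over a local field. In \cite[Section 1.4]{DE26} they propose to combine such operators with the work of Li-Huerta \cite{LH26} in order to attack Conjecture \ref{conj:mult}. In this paper we obtain results in this direction for all $G$.

We first describe the local terms. Let $v$ be a place and $\phi_v$ a \emph{supercuspidal} parameter, meaning one that factors through no proper parabolic subgroup. Let $\tau,\tau'$ be irreducible representations of extended pure inner forms of $G_{F_v}$ with Fargues--Scholze parameter $\phi_v$, viewed as sheaves on $\Bun_G$. There is a canonical finite-dimensional representation $\delta(\tau,\tau')$ of $S_{\phi_v}$ such that $\tau'$ occurs in the Hecke translate $T_V\tau$ with multiplicity $\dim\Hom_{S_{\phi_v}}(\delta(\tau,\tau'),V)$; see Proposition \ref{prop:delta}. Kottwitz's conjecture predicts that $\delta(\tau,\tau')=\rho_\tau\otimes\rho_{\tau'}^\vee$, but we do not assume this. The relation $\delta(\tau,\tau')\neq0$ is an equivalence relation, and we call its classes \emph{packets}.

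Now let $\Sigma$ be a non-empty finite set of places. Let $\pi=\pi_\Sigma\otimes\pi^\Sigma$ be an irreducible admissible representation of $G(\A)$, trivial on a fixed central lattice $\Xi$, whose parameter $\phi_v$ is supercuspidal for every $v\in\Sigma$. Put
\[
S_\phi=\prod_{v\in\Sigma}S_{\phi_v},\qquad \cZ_\Sigma=\prod_{v\in\Sigma}Z(\Gh)^{W_{F_v}},\qquad \cZ=Z(\Gh)^{W_F}.
\]
Let $\Pi$ be the product of the packets of the $\pi_v$, $v\in\Sigma$. A member $\tau\in\Pi$ is a representation of an inner form indexed by a family $\bb=(b_v)_{v\in\Sigma}$ of basic elements. We call $\bb$, and $\tau$, \emph{coherent} if $\bb$ comes from a global inner form that is trivialized outside $\Sigma$. In this case $\tau\otimes\pi^\Sigma$ has a cuspidal multiplicity $m(\tau\otimes\pi^\Sigma)$ (Definition \ref{defi:mult}); otherwise we put $m(\tau\otimes\pi^\Sigma)=0$. Our main theorem is the following.

\begin{thm}[Theorem \ref{thm:main}]\label{thm:intro-main}
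There are finitely many continuous irreducible parameters $\sigma\colon W_F\to\LG$, compatible with $\pi$ at every place, and finite-dimensional representations $\fM_\sigma$ of the finite groups $S_\sigma/\cZ$, such that for every irreducible representation $\rho$ of $S_\phi$
\[
\sum_{\tau\in\Pi}[\delta(\tau,\pi_\Sigma):\rho]\;m(\tau\otimes\pi^\Sigma)=\sum_\sigma\dim\Hom_{S_\sigma}(\fM_\sigma,\rho).
\]
Here $S_\sigma$ is embedded diagonally in $S_\phi$. The representations $\fM_\sigma$ are canonically attached to $\pi$ and do not depend on $\Sigma$.
\end{thm}

This is unconditional. It takes the familiar shape when every $\delta(\pi_v,\pi_v)$ is the trivial character, as \cite[Conjecture X.2.2]{FS} predicts for generic $\pi_v$.

\begin{corol}[Corollary \ref{corol:arthur}]\label{corol:intro-arthur}
Assume that $\delta(\pi_v,\pi_v)$ is the trivial character for all $v\in\Sigma$. Then $\tau\mapsto\rho_\tau:=\delta(\tau,\pi_\Sigma)$ is a bijection $\Pi\to\Irr(S_\phi)$, and for all coherent $\tau\in\Pi$
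\[
m(\tau\otimes\pi^\Sigma)=\sum_\sigma\dim\Big(\fM_\sigma^\vee\otimes\bigotimes_{v\in\Sigma}\rho_{\tau_v}\Big)^{S_\sigma}.
\]
\end{corol}

This is Conjecture \ref{conj:mult} with $\fM_\sigma^\vee$ in the place of $\bigotimes_{w\notin\Sigma}\rho_w$. The next three results need no assumption on $\delta$. The first compares inner forms. Write $\Pi_\bb\subset\Pi$ for the finite set of members with index $\bb$.

\begin{thm}[Theorem \ref{thm:inner}]
For every coherent $\bb$,
\[
\frac{1}{[S_\phi:\cZ_\Sigma]}\sum_{\tau\in\Pi_\bb}\dim\delta(\tau,\pi_\Sigma)\;m(\tau\otimes\pi^\Sigma)=\sum_\sigma\frac{\dim\fM_\sigma}{[S_\sigma:\cZ]}.
\]
In particular the left-hand side does not depend on $\bb$.
\end{thm}

Call $\pi$ \emph{stable} if $S_\sigma=\cZ$ for every continuous parameter $\sigma$ compatible with $\pi$ at all places. In this case one multiplicity determines all the others.

\begin{thm}[Theorem \ref{thm:stable}]
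If $\pi$ is stable, then for every coherent $\tau\in\Pi$
\[
m(\tau\otimes\pi^\Sigma)=\frac{\dim\delta(\pi_\Sigma,\tau)}{\dim\delta(\pi_\Sigma,\pi_\Sigma)}\;m(\pi).
\]
In particular, if $\pi$ is automorphic then so is every such $\tau\otimes\pi^\Sigma$.
\end{thm}

Finally we obtain a case of Langlands functoriality for all reductive groups. Neither group has to be quasi-split, the inner twist does not have to be extended pure, and $\pi$ does not have to be stable.

\begin{thm}[Jacquet--Langlands transfer, Theorem \ref{thm:JL}]\label{thm:intro-JL}
Let $G'$ be an inner twist of $G$ that is trivial outside $\Sigma$. Let $\pi$ be a cuspidal automorphic representation of $G(\A)$ whose parameter is supercuspidal at every $v\in\Sigma$. Then there is a cuspidal automorphic representation $\pi'$ of $G'(\A)$ that has the same parameter as $\pi$ at every $v\in\Sigma$ and satisfies $\pi'^{\,\Sigma}\cong\pi^\Sigma$ for a suitable trivialization of the twist over $\A^\Sigma$.
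\end{thm}

\subsection{Outline of the proof}
For $v\in\Sigma$ choose a representation $V_v$ of $\LG$. Consider the space $\cH_\pi$ of maps from $\pi$ to the cohomology of the stack of shtukas with one leg of type $V_v$ near each $v\in\Sigma$. We compute it in two ways.

\subsubsection{The local computation}
Li-Huerta constructs a sheaf on a product of local stacks $\Bun_G$ whose Hecke translates compute the cohomology of shtukas. Its stalks on the basic strata are the spaces of automorphic forms on the inner forms of $G$. The part of this sheaf with supercuspidal parameters lives on the basic strata and is semisimple. So $\cH_\pi$ is a sum of local spaces, indexed by $\tau\in\Pi$ and taken with multiplicity $m(\tau\otimes\pi^\Sigma)$.

\subsubsection{The global computation}
By Xue's smoothness theorem \cite{Xue20}, the legs can be moved together. So $\cH_\pi$ depends only on $\bigotimes_vV_v$, and it comes from a sheaf on the stack of global parameters. We show that this sheaf has finite length. Its composition factors define the $\sigma$ and the $\fM_\sigma$.

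\subsubsection{The comparison}
Neither the dimension of $\cH_\pi$ nor its Weil group action is enough to separate the representations $\rho$ of $S_\phi$. We therefore use excursion operators with values in $\End(V_v)$. Among them are operators that specialize at $\phi_v$ to a projector onto $\rho_v$. The two sides of Theorem \ref{thm:intro-main} are the traces of the product of these operators in the two descriptions of $\cH_\pi$.

\subsection{Multiplicities and transfer between inner forms}
Over number fields, Conjecture \ref{conj:mult} has been studied with the stable trace formula, notably for $\mathrm{SL}_n$ and its inner forms \cite{LL79,HS12} and for classical groups \cite{Art13}. Over function fields, the transfer between $\mathrm{GL}_n$ and division algebras is proved in \cite{BR17}, also with the trace formula and with no local hypothesis. We know of no earlier result of the type of Theorem \ref{thm:intro-main} or Theorem \ref{thm:intro-JL} for general $G$.

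The closest work is that of Lafforgue and Zhu \cite{LZ18}. They attach to $\pi$ and an elliptic $\sigma$ a representation of $S_\sigma$, under a finiteness hypothesis when $G$ is not split. Our $\fM_\sigma^\vee$ is the version of it that we need, and the formula $m(\pi)=\sum_\sigma\dim\fM_\sigma^{S_\sigma}$, which is the case $\rho=\one$ of Theorem \ref{thm:intro-main}, is theirs. In \cite[Section 3]{LZ18} they conjecture that this representation is a tensor product of local ones. Theorem \ref{thm:intro-main} identifies the effect of the places of $\Sigma$. Section \ref{sec:systems} is a variant of their argument, which rests on a construction of Drinfeld.

The description of sheaves with supercuspidal parameter comes from \cite[Section X.2]{FS}, and the notation $\delta$ follows \cite{HKW22}. Hecke operators are used to prove local statements on stability and endoscopy in \cite{Fu24,KV25}. For Shimura varieties, van Hoften and Sempliner \cite{vHS26}, building on \cite{XZ17}, combine Igusa stacks with the spectral action to compare the cohomology attached to pure inner forms. For the Fargues--Scholze parameters of explicit supercuspidal representations we refer to \cite{CF26}.

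\subsection{Rigid inner forms and the remaining places}
We do not prove Conjecture \ref{conj:mult} in full. We do not show that $\fM_\sigma$ is a product of local terms at the places outside $\Sigma$; this would include multiplicity one theorems for all $G$. We do not compare $\delta$ with labels defined by endoscopic character identities.

The group $G$ is arbitrary, for instance an inner form of $\mathrm{SL}_n$, but exact multiplicities are compared only among the extended pure inner forms of $G$. For the other inner forms we prove only the transfer. An exact formula for them would need a version of Theorem \ref{thm:LH} for the extended Hecke operators of \cite{DE26}, and this is not established here.

\subsection{Notation and conventions}

\subsubsection{Fields}
We let $X$ be the smooth projective geometrically connected curve over $\mathbb{F}_q$ with function field $F$, and put $k=\overline{\mathbb{F}}_q$. For each place $v$ we fix an embedding $\overline F\to\overline F_v$, hence a map of Weil groups $W_v:=W_{F_v}\to W_F$. For a finite set of places $\Omega$ we put $F_\Omega=\prod_{v\in\Omega}F_v$. Coefficients are in $\Lambda=\overline{\mathbb{Q}}_\ell$, with $\ell\nmid q$. We fix $\sqrt q\in\Lambda$ and an isomorphism $\Lambda\cong\mathbb{C}$.

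\subsubsection{Reductive groups}
We put $\LG=\Gh\rtimes Q$, where $Q$ is a finite quotient of $W_F$ through which the action on $\Gh$ factors. We use it at all places, through $W_v\to Q$. Representations of algebraic groups are algebraic, and objects of $\Rep$ are finite-dimensional. We write $[\delta:\rho]$ for the multiplicity of an irreducible $\rho$ in $\delta$. We put $\cZ_v=Z(\Gh)^{W_v}$, so that the Kottwitz map $\kappa$ identifies $B(F_v,G)_\basic$ with $X^*(\cZ_v)$. Characters of these groups are written additively.

\subsubsection{The central lattice}
We fix a place $u\notin\Sigma$ with uniformizer $\varpi_u$. We let $\Xi\subset G(F_u)$ be the group of elements $\lambda(\varpi_u)$, where $\lambda$ runs over the central cocharacters of $G$ defined over $F$. The degree map $G(\A)\to\Hom(X^*(G)^{W_F},\mathbb{Z})$ is injective on $\Xi$. So every irreducible admissible representation of $G(\A)$ becomes trivial on $\Xi$ after a twist by a character that factors through the degree. Such a character is defined on all inner forms of $G$.

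\section{Hecke systems}\label{sec:systems}

This section is formal, and will be applied both locally and globally. We fix an abstract group $\Gamma$ with a homomorphism to $Q$, and put $\cZ_\Gamma=Z(\Gh)^\Gamma$.

\subsection{Parameters}
A \emph{parameter} of $\Gamma$ is a homomorphism $\sigma\colon\Gamma\to\LG(\Lambda)$ over $Q$. It is \emph{irreducible} if its image normalizes no proper parabolic subgroup of $\Gh$. Let $R_\Gamma$ be the coordinate ring of the affine scheme of all parameters, with its conjugation action of $\Gh$. For $V\in\Rep(\Gh)$ put
\[
E_\Gamma(V)=(R_\Gamma\otimes\End V)^{\Gh}.
\]
An element $e$ of this algebra has a value $e(\sigma)\in\End_{S_\sigma}(V)$ at each parameter. There are natural maps $R_\Gamma^{\Gh}\to E_\Gamma(V)$ and $E_\Gamma(V)\otimes E_\Gamma(V')\to E_\Gamma(V\otimes V')$, and $E_\Gamma(V)$ is functorial in $\Gamma$.

Every character of $R_\Gamma^{\Gh}$ is evaluation at some parameter. This is the algebraic part of \cite[Proposition 11.7]{Laf18}. We also need the following standard facts, cf.\ \cite{Ric88}.

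\begin{lem}\label{lem:irred}
Let $\sigma$ be an irreducible parameter.
\begin{enumerate}
\item The group $S_\sigma\cap Z(\Gh)=\cZ_\Gamma$ has finite index in $S_\sigma$.
\item The orbit map $R_\Gamma\to\cO(\Gh/S_\sigma)$ is surjective. Hence so is the evaluation map $E_\Gamma(V)\to\End_{S_\sigma}(V)$.
\item A parameter that defines the same character of $R_\Gamma^{\Gh}$ as $\sigma$ is $\Gh$-conjugate to $\sigma$.
\end{enumerate}
\end{lem}

\begin{proof}
By noetherianity, for all large finite subsets $J\subset\Gamma$ the tuple $\sigma(J)\in(\LG)^J$ has centralizer $S_\sigma$ and normalizes no proper parabolic subgroup. Suppose that this tuple has a limit under a cocharacter $\lambda$ of $\Gh$. Then it normalizes the parabolic subgroup of $\lambda$, so $\lambda$ is central in $\Gh$, and the existence of the limit forces $\lambda$ to centralize the tuple.

By the Hilbert--Mumford criterion the orbit of $\sigma(J)$ is therefore closed, which gives (2). Its stabilizer is reductive and has only central cocharacters, which gives (1). If $\sigma'$ is as in (3), then $\sigma'(J)$ degenerates to a conjugate of $\sigma(J)$ along a cocharacter. This cocharacter centralizes the limit, so it takes values in $\cZ_\Gamma$, and $\sigma'(J)$ is conjugate to $\sigma(J)$. The conjugating elements form non-empty closed subsets of $\Gh$ that decrease with $J$, so they have a common point.
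\end{proof}

\begin{lem}\label{lem:presentation}
For every $e\in E_\Gamma(V)$ there are a finite set $I$, a representation $U\in\Rep((\LG)^I)$, an element $\gamma\in\Gamma^I$ and $\Gh$-equivariant maps $\alpha\colon V\to V\otimes U$, $\alpha'\colon V\otimes U\to V$ such that
\[
e=\alpha'\circ(1\otimes\sigma^{\mathrm{univ}}(\gamma))\circ\alpha,
\]
where $\sigma^{\mathrm{univ}}$ is the universal parameter over $R_\Gamma$.
\end{lem}

\begin{proof}
The ring $R_\Gamma$ is the union of the images of the rings $\cO((\LG)^J)$ under evaluation at tuples $\gamma\in\Gamma^J$. Each $\cO((\LG)^J)$ is the union of the spaces of matrix coefficients of representations $U_0$. Taking $\Gh$-invariants is exact. So $e$ is the partial trace over $U_0$ of $(1\otimes\sigma^{\mathrm{univ}}(\gamma))\circ\varphi$, for some $U_0$, $\gamma$ and $\varphi\in\End_{\Gh}(V\otimes U_0)$. Add to $J$ one index, carrying the diagonal restriction of $U_0^\vee$ and the element $1\in\Gamma$. Take for $\alpha$ the coevaluation followed by $\varphi$, and for $\alpha'$ the evaluation.
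\end{proof}

\subsection{Drinfeld's construction}
The following structure is shared by the cohomology of global shtukas and by local Hecke operators.

\begin{defi}
A \textbf{Hecke system} for $\Gamma$ is a $\Lambda$-linear functor $\cH$ from $\Rep(\Gh)$ to vector spaces, together with an action of $\Gamma^I$ on $\cH(V\otimes U)$ for every finite set $I$, every $V\in\Rep(\Gh)$ and every $U\in\Rep((\LG)^I)$. These actions are functorial in $V$ and $U$ and satisfy the following conditions.
\begin{enumerate}
\item For a map $I\to J$, the action of $\Gamma^J$ attached to the restriction of $U$ to $(\LG)^J$ is the restriction of the action of $\Gamma^I$.
\item If $I=I_1\sqcup I_2$ and $U=U_1\boxtimes U_2$, then $\Gamma^{I_2}$ acts by the action attached to the pair $(V\otimes U_1,U_2)$.
\item If $U$ is a representation of $Q^I$, then $\Gamma^I$ acts on $\cH(V\otimes U)=\cH(V)\otimes U$ through $U$.
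\end{enumerate}
\end{defi}

We recall the construction of \cite[Section 6]{LZ18}. Let $\cN=\bigoplus_V\cH(V)\otimes V^\vee$, with $V$ running over the irreducible representations of $\Gh$, so that
\[
\cH(V)=(\cN\otimes V)^{\Gh}.
\]
For $U\in\Rep(\LG)$ and $\gamma\in\Gamma$, the action of $\gamma$ on the functor $V\mapsto\cH(V\otimes U)$ is a $\Gh$-equivariant automorphism of $\cN\otimes U$. Its matrix coefficients are endomorphisms of $\cN$. By functoriality in $U$ they depend only on $\gamma$ and on the corresponding function on $\LG$. Conditions (1)--(3) say that they commute and satisfy the relations defining $R_\Gamma$. Thus $\cN$ is a $\Gh$-equivariant $R_\Gamma$-module, and $\gamma\in\Gamma^I$ acts on $(\cN\otimes V\otimes U)^{\Gh}$ through $\sigma^{\mathrm{univ}}(\gamma)$.

In particular $E_\Gamma(V)$ acts on $\cH(V)$. An element $e$, presented as in Lemma \ref{lem:presentation}, acts by the composite
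\begin{equation}\label{eq:excursion}
\cH(V)\xrightarrow{\ \alpha\ }\cH(V\otimes U)\xrightarrow{\ \gamma\ }\cH(V\otimes U)\xrightarrow{\ \alpha'\ }\cH(V).
\end{equation}
For $e\in R_\Gamma^{\Gh}$ these are the usual excursion operators.

\subsection{Composition factors}
Let $\sigma$ be an irreducible parameter and $M\in\Rep(S_\sigma)$. Write $L(\sigma,M)$ for the equivariant $R_\Gamma$-module of sections of the vector bundle on $\Gh/S_\sigma$ with fiber $M^\vee$. Then
\begin{equation}\label{eq:L}
(L(\sigma,M)\otimes V)^{\Gh}=\Hom_{S_\sigma}(M,V),
\end{equation}
and $e\in E_\Gamma(V)$ acts on this space through $e(\sigma)$.

\begin{prop}\label{prop:structure}
Let $\cH$ be a Hecke system for $\Gamma$. Let $\Gamma_0\to\Gamma$ be a homomorphism, $\phi$ an irreducible parameter of $\Gamma_0$, and $\chi$ a character of $\cZ_\Gamma$. Assume that
\begin{enumerate}
\item every $\cH(V)$ is finite-dimensional;
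\item every $f\in R_{\Gamma_0}^{\Gh}$ acts on every $\cH(V)$ by the scalar $f(\phi)$;
\item $\cH(V)=0$ whenever $\cZ_\Gamma$ acts on $V$ by a character other than $\chi$.
\end{enumerate}
Then the equivariant module $\cN$ has finite length. Its composition factors are of the form $L(\sigma,M)$, where $\sigma|_{\Gamma_0}$ is conjugate to $\phi$ and $M$ is irreducible with $\cZ_\Gamma$ acting by $\chi$. Let $\fM_\sigma$ be the direct sum of the $M$ that occur with $\sigma$, counted with multiplicity. Then for all $V$ and all $e\in E_\Gamma(V)$
\begin{equation}\label{eq:trace}
\tr\big(e\mid\cH(V)\big)=\sum_\sigma\tr\big(e(\sigma)\mid\Hom_{S_\sigma}(\fM_\sigma,V)\big),
\end{equation}
where $\sigma$ runs over a finite set of $\Gh$-conjugacy classes.
\end{prop}

\begin{proof}
Write $R=R_\Gamma$, and let $L$ be a simple subquotient of $\cN$. Some $(L\otimes V)^{\Gh}$ is non-zero, and it is finite-dimensional by (1). So $R^{\Gh}$ has an eigenvector in $L$, and by simplicity it acts on $L$ by a character $\nu$. Let $\sigma$ be a parameter giving $\nu$. By (2) and Lemma \ref{lem:irred}(3), $\sigma|_{\Gamma_0}$ is conjugate to $\phi$. Hence $\sigma$ is irreducible.

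Let $\mathfrak a$ be the kernel of $R\to\cO(\Gh/S_\sigma)$ and $\mathfrak b$ the annihilator of $L$. We claim that $\mathfrak aL=0$. If not, then $\mathfrak aL=L$. The module $L$ is generated by any non-zero finite-dimensional $\Gh$-stable subspace, so $\mathfrak a+\mathfrak b=R$ by Nakayama's lemma. Taking invariants gives $\mathfrak a^{\Gh}+\mathfrak b^{\Gh}=R^{\Gh}$. This is absurd, since both summands equal $\ker\nu$. By Lemma \ref{lem:irred}(2), $L$ is now a simple equivariant module over $\cO(\Gh/S_\sigma)$. So $L=L(\sigma,M)$ with $M$ irreducible, and $\cZ_\Gamma$ acts on $M$ by $\chi$ because of (3).

To bound the length, choose a non-zero $V_1\in\Rep(\Gh)$ on which $\cZ_\Gamma$ acts by $\chi$. The image of $S_\phi$ in $\Gh_\ad$ is finite; choose $V_2\in\Rep(\Gh_\ad)$ containing all of its irreducible representations. For $L(\sigma,M)$ as above we may assume $\sigma|_{\Gamma_0}=\phi$. Then $M\otimes V_1^\vee$ is a non-zero representation of the subgroup $S_\sigma/\cZ_\Gamma$ of this finite group, so $\Hom_{S_\sigma}(M,V_1\otimes V_2)\neq0$. Thus the exact functor $N\mapsto(N\otimes V_1\otimes V_2)^{\Gh}$ kills no simple subquotient of $\cN$. Every non-zero equivariant module has a simple subquotient, so the length of $\cN$ is at most $\dim\cH(V_1\otimes V_2)$. Formula \eqref{eq:trace} follows from \eqref{eq:L}.
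\end{proof}

\section{Supercuspidal packets}\label{sec:local}

In this section we fix a place $v$ and construct the representations $\delta(\tau,\tau')$. We write $\cD_v=\cD_{\mathrm{lis}}(\Bun_G,\Lambda)$ and $\Par_G$ for the automorphic category and the stack of parameters of $G_{F_v}$, and we put $E_v(V)=E_{W_v}(V)$.

\subsection{Hecke operators}\label{sec:FS}
We use the following results of \cite{FS}.
\begin{enumerate}
\item There is a monoidal functor $V\mapsto T_V$ from $\Rep(\Gh)$ to endofunctors of $\cD_v$. Each $T_V$ preserves colimits and compact objects, and $T_{V^\vee}$ is left and right adjoint to it. For $U\in\Rep((\LG)^I)$ the group $W_v^I$ acts on $T_U$. For every $A\in\cD_v$ and every linear functor $\Phi$ from $\cD_v$ to vector spaces, this makes $V\mapsto\Phi(T_VA)$ a Hecke system. These structures come from the spectral action of $\Perf(\Par_G)$. In particular \eqref{eq:excursion} defines an action of $E_v(V)$ on the functor $T_V$, compatible with tensor products \cite[Theorems IX.0.1, IX.2.2, X.0.1]{FS}.
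\item Let $b$ be basic and $\tau$ an irreducible smooth representation of $G_b(F_v)$, viewed in $\cD_v$ by extension by zero. We put $\kappa(\tau)=\kappa(b)$. An excursion operator $f\in R_{W_v}^{\Gh}$ commutes with the $T_V$ and acts on $\tau$ by $f(\phi_\tau)$, where $\phi_\tau$ is the Fargues--Scholze parameter. This parameter is compatible with central characters, with twisting, and with homomorphisms that induce an isomorphism of adjoint groups \cite[Theorem I.9.6]{FS}.
\item For basic $b$, the twisting isomorphism $\Bun_G\cong\Bun_{G_b}$ commutes with Hecke operators \cite[Corollary III.4.3, Section IX.7]{FS}.
\item If $\cZ_v$ acts on $V$ by a character $\chi$, then $T_V$ sends sheaves on the component $\kappa=x$ to sheaves on the component $\kappa=x-\chi$ \cite[Lemma 5.3.2]{Zou24}. We use the sign convention of \cite{DE26}; the sign plays no role in the proofs.
\item Let $\phi$ be a supercuspidal parameter, that is, a continuous irreducible parameter of $W_v$. Its connected component $C\subset\Par_G$ consists of unramified twists of $\phi$ and cuts out a Hecke-stable direct factor $\cD_v^C$ of $\cD_v$. All objects of $\cD_v^C$ vanish on the non-basic strata, and
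\[
\cD_v^C=\prod_{b\ \basic}D(\cR_b^C).
\]
Here $\cR_b^C$ is the product of the Bernstein blocks of $G_b(F_v)$ with parameters in $C$. These blocks are supercuspidal \cite[Section X.2]{FS}.
\end{enumerate}
We fix a supercuspidal $\phi$. Let $\Irr_\phi$ be the set of all irreducible $\tau$, on all basic strata, with $\phi_\tau=\phi$.

\subsection{Semisimplicity}
The blocks in $\cR_b^C$ are not semisimple when the center of $G(F_v)$ is not compact. The next lemma shows that this causes no harm.

\begin{lem}\label{lem:semisimple}
For $\tau\in\Irr_\phi$ and $V\in\Rep(\Gh)$, the object $T_V\tau$ is a finite direct sum of shifts of elements of $\Irr_\phi$. An element $\tau'$ occurs in $T_V\tau$ if and only if $\tau$ occurs in $T_{V^\vee}\tau'$.
\end{lem}

\begin{proof}
Let $A$ be the maximal split central torus of $G_{F_v}$. Let $\xi_1,\dots,\xi_r$ be the values at a uniformizer of a basis of $X_*(A)$, let $\Xi_v$ be the group they generate, and let $\omega$ be the character by which $\Xi_v$ acts on $\tau$. Class field theory for $A$ attaches to $\xi_i$ a function $z_i$ on $\Par_G$. By compatibility with central characters, $z_i$ acts as $\xi_i$ on every irreducible representation of every $G_b(F_v)$ with $b$ basic. An element of the Bernstein center is determined by its action on irreducible representations, so the same holds on all smooth representations.

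Let $\cK\in\Perf(\Par_G)$ be the Koszul complex of the functions $z_i-\omega(\xi_i)$. The functor $\cK*-$ commutes with $T_V$, preserves each $D(\cR_b^C)$, and is right $t$-exact there. For $Y\in\cR_b^C$ we have $H^0(\cK*Y)=Y_\omega$, the largest quotient on which $\Xi_v$ acts by $\omega$. Projective representations are projective over $\Lambda[\Xi_v]$, so $\cK*P=P_\omega$ for $P$ projective. By \cite[Theorem 1.3.3.2]{HA}, $\cK*-$ is the left derived functor of $Y\mapsto Y_\omega$ on bounded above complexes. The objects of $\cR_b^C$ on which $\Xi_v$ acts by $\omega$ form a semisimple category, since they are supercuspidal and $G_b(F_v)/\Xi_v$ has compact center. So $\cK*Y$ is a direct sum of shifts of irreducible representations for every bounded above complex $Y$.

Choose a surjection onto $\tau$ from a finitely generated projective object $P$. Then $\tau$ is a direct summand of $\cK*P$, so $T_V\tau$ is a direct summand of $\cK*T_VP$. The latter is compact, hence is a finite direct sum of shifts of irreducible representations. By Krull--Schmidt so is $T_V\tau$. The summands have parameter $\phi$ because excursion operators commute with $T_V$.

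There are no extensions, in any degree, between non-isomorphic irreducible supercuspidal representations. So $\tau'$ occurs in $T_V\tau$ if and only if $\mathrm{RHom}(T_V\tau,\tau')\neq0$. The last claim follows by adjunction.
\end{proof}

\subsection{The representations $\delta$}
For $\tau,\tau'\in\Irr_\phi$ put
\[
M_V(\tau,\tau')=\bigoplus_j\Hom\big(\tau',H^j(T_V\tau)\big).
\]
Its dimension is the total number of shifts of $\tau'$ in $T_V\tau$. We sum over all degrees, so that we never need to know whether $T_V$ is $t$-exact.

\begin{prop}\label{prop:delta}
\begin{enumerate}
\item There is a unique $\delta(\tau,\tau')\in\Rep(S_\phi)$, up to isomorphism, such that for all $V$ and all $e\in E_v(V)$
\[
\tr\big(e\mid M_V(\tau,\tau')\big)=\tr\big(e(\phi)\mid\Hom_{S_\phi}(\delta(\tau,\tau'),V)\big).
\]
The group $\cZ_v$ acts on it by $\kappa(\tau)-\kappa(\tau')$. The multiplicity $[\delta(\tau,\tau'):\one]$ is $1$ if $\tau=\tau'$ and $0$ otherwise.
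\item The relation $\delta(\tau,\tau')\neq0$ is an equivalence relation on $\Irr_\phi$. Each class has finitely many elements on each stratum.
\item For $\tau,\tau''\in\Irr_\phi$ and irreducible representations $\rho,\rho'$ of $S_\phi$,
\begin{equation}\label{eq:composition}
\sum_{\tau'}[\delta(\tau,\tau'):\rho']\,[\delta(\tau',\tau''):\rho]=\dim\Hom_{S_\phi}\big(\delta(\tau,\tau''),\rho\otimes\rho'\big).
\end{equation}
\end{enumerate}
\end{prop}

\begin{proof}
(1) The Hecke system $V\mapsto M_V(\tau,\tau')$ satisfies the hypotheses of Proposition \ref{prop:structure} with $\Gamma_0=\Gamma=W_v$ and $\chi=\kappa(\tau)-\kappa(\tau')$, by Lemma \ref{lem:semisimple} and Section \ref{sec:FS}(2), (4). This gives $\delta(\tau,\tau')$. Every irreducible representation $\rho$ of $S_\phi$ occurs in some $V$, and by Lemma \ref{lem:irred}(2) there is an $e$ such that $e(\phi)$ is a projector onto one copy of $\rho$. For this $e$,
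\begin{equation}\label{eq:localtrace}
\tr\big(e\mid M_V(\tau,\tau')\big)=[\delta(\tau,\tau'):\rho].
\end{equation}
This proves uniqueness, and the case $V=\one$ gives the last assertion.

(2) We have $\delta(\tau,\tau')\neq0$ if and only if $\tau'$ occurs in some $T_V\tau$. This relation is reflexive. It is symmetric and transitive by Lemma \ref{lem:semisimple} and the identity $T_VT_{V'}=T_{V\otimes V'}$. By Lemma \ref{lem:irred}(1), only finitely many irreducible representations of $S_\phi$ have a given character on $\cZ_v$. If $V$ contains all of them, then every $\tau'$ equivalent to $\tau$ on the corresponding stratum occurs in $T_V\tau$. So there are finitely many such $\tau'$.

(3) Choose $(V,e)$ for $\rho$ and $(V',e')$ for $\rho'$ as in \eqref{eq:localtrace}. The trace of $e\otimes e'$ on $M_{V\otimes V'}(\tau,\tau'')$ is the right-hand side of \eqref{eq:composition}. The filtration of $T_{V'}\tau$ by truncations is preserved by $e'$, and it splits by Lemma \ref{lem:semisimple}. Applying $T_V$, we get a filtration of $M_{V\otimes V'}(\tau,\tau'')$ that is stable under $e\otimes e'$. Its associated graded space is $\bigoplus_{\tau'}M_V(\tau',\tau'')\otimes M_{V'}(\tau,\tau')$, with $e$ and $e'$ acting on the two factors. The trace on this space is the left-hand side.
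\end{proof}

\begin{defi}
The equivalence classes in Proposition \ref{prop:delta}(2) are called \textbf{packets}.
\end{defi}

It is expected that $\Irr_\phi$ is a single packet; we do not use this. By Section \ref{sec:FS}(3), the packets and the $\delta(\tau,\tau')$ are unchanged when $G$ is replaced by $G_b$ with $b$ basic.

\begin{corol}\label{corol:local}
Let $\Pi$ be a packet.
\begin{enumerate}
\item For $\tau,\tau''\in\Pi$ and $\rho\in\Irr(S_\phi)$,
\[
\sum_{\tau'\in\Pi}[\delta(\tau',\tau''):\rho]\,\dim\delta(\tau,\tau')=\dim\rho\cdot\dim\delta(\tau,\tau'').
\]
\item If $\pi\in\Pi$ and $\delta(\pi,\pi)=\one$, then $\tau\mapsto\delta(\tau,\pi)$ is a bijection $\Pi\to\Irr(S_\phi)$.
\end{enumerate}
\end{corol}

\begin{proof}
(1) Let $\chi$ be the character of $\cZ_v$ on $\rho$, and put $\chi'=\kappa(\tau)-\kappa(\tau'')-\chi$. Multiply \eqref{eq:composition} by $\dim\rho'$ and sum over the $\rho'$ with character $\chi'$ on $\cZ_v$. The left-hand side becomes that of (1). On the right, $\bigoplus_{\rho'}\rho'^{\oplus\dim\rho'}=\Ind_{\cZ_v}^{S_\phi}\chi'$, and its tensor product with $\rho$ is a sum of $\dim\rho$ copies of $\Ind_{\cZ_v}^{S_\phi}(\chi+\chi')$. We conclude by Frobenius reciprocity.

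(2) Take $\tau=\tau''=\pi$ in \eqref{eq:composition}. The right-hand side is $1$ if $\rho'\cong\rho^\vee$ and $0$ otherwise. For $\tau'\in\Pi$, both $\delta(\pi,\tau')$ and $\delta(\tau',\pi)$ are non-zero. So they are irreducible and dual to each other, and each $\rho$ arises from exactly one $\tau'$.
\end{proof}

\section{The multiplicity formula}\label{sec:global}

We return to the global field $F$ and the non-empty finite set $\Sigma$.

\subsection{Inner forms}
Let $B(F,G)_\basic$ be the set of basic elements of the global Kottwitz set. They are represented by Frobenius-conjugacy classes in $G(F\otimes k)$, cf.\ \cite[Theorem C]{LH26}. An element $\beta$ defines an inner form $G_\beta$, and it has localizations $\beta_v$, almost all trivial.

We call a family $\bb=(b_v)_{v\in\Sigma}$ of local basic elements \emph{coherent} if the character $\kappa(\bb)=(\kappa(b_v))_v$ of $\cZ_\Sigma$ is trivial on the diagonal subgroup $\cZ$. By \cite[Section 15]{Kot14}, this holds if and only if there is a $\beta$ with $\beta_v=b_v$ for $v\in\Sigma$ and $\beta_w=1$ for $w\notin\Sigma$. We then write $\beta\mapsto\bb$. Twisting by one such $\beta$ identifies the set of all of them with the finite set $\ker^1(F,G_\beta)$. For each of them there is an isomorphism $G_\beta(\A)\cong G_\bb(F_\Sigma)\times G(\A^\Sigma)$, canonical up to an inner automorphism, where $G_\bb(F_\Sigma)=\prod_vG_{b_v}(F_v)$.

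\begin{defi}\label{defi:mult}
For coherent $\bb$ put
\[
\widetilde\cA_\bb=\bigoplus_{\beta\mapsto\bb}C_c^\infty\big(G_\beta(F)\backslash G_\beta(\A)\big),\qquad
\cA_\bb=\bigoplus_{\beta\mapsto\bb}C_c^\infty\big(G_\beta(F)\backslash G_\beta(\A)/\Xi\big).
\]
For an irreducible representation $\tau\otimes\pi^\Sigma$ of $G_\bb(F_\Sigma)\times G(\A^\Sigma)$, put
\[
m(\tau\otimes\pi^\Sigma)=\dim\Hom(\tau\otimes\pi^\Sigma,\cA_\bb).
\]
If $\bb$ is not coherent, put $m(\tau\otimes\pi^\Sigma)=0$.
\end{defi}

The sum over $\beta$ is the same as in \cite[Section 12]{Laf18}; it has one term when the Hasse principle holds. A function that generates a sum of supercuspidal blocks at some place is a cusp form. The cusp forms in $\cA_\bb$ form an admissible representation \cite{Har74,MW95}, which is unitary and hence semisimple. So for the representations that we consider, $m$ is the cuspidal multiplicity and is finite.

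\subsection{Cohomology of shtukas}
For $V\in\Rep(\Gh)$ let $\widetilde H^j(V)$ be the compactly supported cohomology of the stacks of $G$-shtukas with coefficients in the Satake sheaf of $V$, taken at a geometric generic point and in the limit over all levels.

\begin{thm}[{\cite[Section 12]{Laf18}, \cite{Xue20}; see also \cite[Section 5]{LZ18}}]\label{thm:xue}
The functor $\widetilde H^j$ is a Hecke system for $W_F$ with values in smooth representations of $G(\A)$. At each finite level the Weil group actions are continuous and almost everywhere unramified. We have $\widetilde H^j(V)=0$ if $\cZ$ acts on $V$ by a non-trivial character, and $\widetilde H^0(\one)=\widetilde\cA_{\one}$.
\end{thm}

The degree decomposes the stacks of shtukas into open and closed substacks, which $\Xi$ permutes freely. So $\widetilde H^j(V)$ and $\widetilde\cA_\bb$ are free over $\Lambda[\Xi]$. We write $H^j(V)$ for the $\Xi$-coinvariants of $\widetilde H^j(V)$. The $\Xi$-coinvariants of $\widetilde\cA_\bb$ are $\cA_\bb$.

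Let $\Omega$ be a non-empty finite set of places such that $G$ extends to a reductive group scheme over $X_\Omega=X\setminus\Omega$. Put $K^\Omega=\prod_{w\notin\Omega}G(\cO_w)$. Li-Huerta defines the stack $\Bun_{G,X_\Omega}$, whose points over a perfectoid space $Y$ are the $G$-bundles on $(X_\Omega)^{\mathrm{an}}_Y$ with an isomorphism to their pullback by the Frobenius of $Y$. Restriction to the punctured discs at the places of $\Omega$ gives a map $\loc_\Omega$ to the product of the local stacks $\Bun_G$. We put
\[
\cL_\Omega=\loc_{\Omega,!}\Lambda\in\bigotimes_{v\in\Omega}\cD_v .
\]
The pushforward is formed with the sheaf theory of \cite{LH26}, which recovers the categories $\cD_v$ and their Hecke operators. We write $i_1$ for the inclusion of the product of the trivial strata.

\begin{thm}[{\cite[Theorem E]{LH26}}]\label{thm:LH}
For $v\in\Omega$ let $I_v$ be a finite set and $V_v\in\Rep((\LG)^{I_v})$. There are natural isomorphisms
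\[
H^j\Big(i_1^*\big({\textstyle\bigotimes_vT_{V_v}}\big)\cL_\Omega\Big)\cong\widetilde H^j\big({\textstyle\bigotimes_vV_v}\big)^{K^\Omega}
\]
of representations of $G(F_\Omega)\times\prod_vW_v^{I_v}$.
\end{thm}

This is proved in the body of \cite{LH26} for all connected reductive $G$. On cohomology groups it rests on \cite{Xue20}, as explained in the remark following Theorem E there. The isomorphism is obtained by base change in the Cartesian square of \cite[Theorem D]{LH26}. Its naturality means that it is functorial in the Satake sheaves and compatible with fusion inside each $I_v$, so that it commutes with the three arrows of \eqref{eq:excursion}. This is also how it recovers the local-global compatibility of \cite{LH23}. We use it in the following form.

\begin{corol}\label{corol:equivariance}
Let $V_v\in\Rep(\LG)$ for $v\in\Omega$, and put $V=\bigotimes_vV_v$. The isomorphism of Theorem \ref{thm:LH} is linear over $\bigotimes_vE_v(V_v)$. This algebra acts on the left through the functors $T_{V_v}$, and on the right through its map to $E_{W_F}(V)$.
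\end{corol}

\begin{proof}
Present $e\in E_v(V_v)$ as in Lemma \ref{lem:presentation}. On both sides it acts by the composite \eqref{eq:excursion}, with the auxiliary legs placed at $v$.
\end{proof}

\begin{lem}\label{lem:stalk}
Let $\bb$ be coherent and let $\Omega\supset\Sigma$ be large enough. Then the restriction of $\cL_\Omega$ to the stratum given by $\bb$ at $\Sigma$ and by $1$ at $\Omega\setminus\Sigma$ is $\widetilde\cA_\bb^{\,K^\Omega}$, placed in degree $0$.
\end{lem}

\begin{proof}
For trivial $\bb$ this is Theorem \ref{thm:LH} with no legs; compare \cite[Theorem B]{LH26}. In general choose $\beta\mapsto\bb$. For large $\Omega$, the class $\beta$ is represented by an element of $G(X_{\Omega,k})$, and $G_\beta$ extends to a reductive group scheme over $X_\Omega$. Over $X_{\Omega,k}$ this group scheme is $G$, with the Frobenius twisted by $\beta$. Let $\mathcal P_\beta$ be the trivial $G$-bundle with the Frobenius structure given by $\beta$. Then $\mathcal P\mapsto\underline{\mathrm{Isom}}(\mathcal P_\beta,\mathcal P)$ is an isomorphism $\Bun_{G,X_\Omega}\cong\Bun_{G_\beta,X_\Omega}$. It is compatible with $\loc_\Omega$ and with the local twisting isomorphisms, and the latter send our stratum to the trivial one. By Lang's theorem $\beta$ can be trivialized over $\cO_w$ for $w\notin\Omega$, so the two groups $K^\Omega$ correspond. Now apply the first case to $G_\beta$.
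\end{proof}

\subsection{The Hecke system of a representation}
From now on $\pi$ is an irreducible admissible representation of $G(\A)$ that is trivial on $\Xi$. We write $\phi_w$ for the Fargues--Scholze parameter of $\pi_w$, and we assume that $\phi_v$ is supercuspidal for $v\in\Sigma$. We let $\Pi$ be the product of the packets of the $\pi_v$, $v\in\Sigma$. For $\tau,\tau'\in\Pi$ we put $\delta(\tau,\tau')=\boxtimes_{v\in\Sigma}\,\delta(\tau_v,\tau'_v)$, a representation of $S_\phi=\prod_{v\in\Sigma}S_{\phi_v}$. Finally we put
\[
\cH_\pi(V)=\bigoplus_j\Hom_{G(\A)}\big(\pi,H^j(V)\big).
\]
This is a Hecke system for $W_F$.

\begin{lem}\label{lem:localglobal}
For every place $w$, each $f\in R_{W_w}^{\Gh}$ acts on $\cH_\pi(V)$ by $f(\phi_w)$.
\end{lem}

\begin{proof}
Every representation of $\Gh$ is a direct summand of one that extends to $\LG$, so we may assume $V\in\Rep(\LG)$. Take $\Omega$ containing $u$, $w$ and the places where $\pi$ is ramified, and apply Corollary \ref{corol:equivariance} with $V$ placed at $w$. It shows that $f$ acts on $\widetilde H^j(V)^{K^\Omega}$, and hence on $H^j(V)^{K^\Omega}$, through its image in the Bernstein center of $G(F_w)$. This element acts on $\pi_w$ by $f(\phi_w)$.
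\end{proof}

\begin{prop}\label{prop:comparison}
For $v\in\Sigma$ let $V_v\in\Rep(\LG)$, and assume that $\cZ$ acts trivially on $V=\bigotimes_vV_v$. There is an isomorphism of modules over $\bigotimes_{v\in\Sigma}E_v(V_v)$
\[
\cH_\pi(V)\cong\bigoplus_{\tau\in\Pi}\Big(\bigotimes_{v\in\Sigma}M_{V_v}(\tau_v,\pi_v)\Big)^{\oplus m(\tau\otimes\pi^\Sigma)},
\]
and both sides are finite-dimensional.
\end{prop}

\begin{proof}
Put $T=\bigotimes_{v\in\Sigma}T_{V_v}$. Let $B$ be the finite set of families $\bb$ such that $\kappa(\bb)$ occurs in $\boxtimes_vV_v$. They are all coherent. Choose $\Omega\supset\Sigma\cup\{u\}$ such that $\pi$ is unramified outside $\Omega$ and Lemma \ref{lem:stalk} holds for all $\bb\in B$. Let $C_v$ be the component of $\phi_v$.

We apply three operations to $\cL_\Omega$. We project to $\cD_v^{C_v}$ at each $v\in\Sigma$, we restrict to the trivial stratum at each place of $\Omega\setminus\Sigma$, and we take derived $\Xi$-coinvariants at $u$. Call the result $\cB$. All three operations commute with $T$ and with the action of the $E_v(V_v)$. Since $\widetilde H^j(V)$ is free over $\Lambda[\Xi]$, Corollary \ref{corol:equivariance} identifies $H^j(i_1^*T\cB)$ with the direct summand of $H^j(V)^{K^\Omega}$ cut out by the components $C_v$. Every map from $\pi_\Omega$ lands in this summand.

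By Section \ref{sec:FS}(5), $\cB$ is the direct sum of its restrictions $\cB_\bb$ to the basic strata. By Section \ref{sec:FS}(4), only the $\bb\in B$ contribute to $i_1^*T\cB$. For these, Lemma \ref{lem:stalk} shows that $\cB_\bb$ is the direct summand of $\cA_\bb^{K^\Omega}$ cut out by the $C_v$, placed in degree $0$. It consists of cusp forms. So it is a direct sum, with finite multiplicities, of irreducible representations $\tau\boxtimes\pi'$ of $G_\bb(F_\Sigma)\times G(F_{\Omega\setminus\Sigma})$. On such a summand,
\[
T(\tau\boxtimes\pi')=\big(\boxtimes_{v\in\Sigma}T_{V_v}\tau_v\big)\boxtimes\pi',
\]
and $E_v(V_v)$ acts through the factor at $v$. Taking cohomology and maps from $\pi_\Omega$, we obtain
\begin{equation}\label{eq:finitelevel}
\bigoplus_j\Hom\big(\pi_\Omega,H^j(V)^{K^\Omega}\big)\cong\bigoplus_{\tau\in\Pi}\Big(\bigotimes_{v\in\Sigma}M_{V_v}(\tau_v,\pi_v)\Big)\otimes\Hom\big(\tau\otimes\pi_{\Omega\setminus\Sigma},\cA_{\bb(\tau)}^{K^\Omega}\big),
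\end{equation}
where $\bb(\tau)$ is the index of $\tau$ and the sum is over the $\tau$ with $\bb(\tau)\in B$. By Proposition \ref{prop:delta}(2) there are finitely many such $\tau$, so both sides are finite-dimensional.

Now enlarge $\Omega$. Evaluation on spherical vectors makes the left-hand sides of \eqref{eq:finitelevel} into a decreasing family of finite-dimensional spaces with intersection $\cH_\pi(V)$. So the left-hand side equals $\cH_\pi(V)$ for large $\Omega$. In the same way, each of the finitely many $\Hom$ spaces on the right has dimension $m(\tau\otimes\pi^\Sigma)$ for large $\Omega$.
\end{proof}

\subsection{Proof of the formula}
A parameter $\sigma$ of $W_F$ is \emph{compatible with $\pi$} if, for every place $w$, the semisimplification of $\sigma|_{W_w}$ is conjugate to $\phi_w$. For $v\in\Sigma$ we then have $\sigma|_{W_v}=g_v\phi_vg_v^{-1}$ with $g_v\in\Gh$, by Lemma \ref{lem:irred}(3). The map $s\mapsto(g_v^{-1}sg_v)_{v\in\Sigma}$ embeds $S_\sigma$ into $S_\phi$. This embedding is well defined up to conjugation in $S_\phi$.

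\begin{thm}\label{thm:main}
The Hecke system $\cH_\pi$ determines a finite set of conjugacy classes of continuous irreducible parameters $\sigma\colon W_F\to\LG$ compatible with $\pi$, and non-zero finite-dimensional representations $\fM_\sigma$ of $S_\sigma/\cZ$. This set is non-empty if and only if $\pi$ embeds in some $H^j(V)$. For every $\rho\in\Irr(S_\phi)$,
\begin{equation}\label{eq:main}
\sum_{\tau\in\Pi}[\delta(\tau,\pi_\Sigma):\rho]\;m(\tau\otimes\pi^\Sigma)=\sum_\sigma\dim\Hom_{S_\sigma}(\fM_\sigma,\rho).
\end{equation}
\end{thm}

\begin{proof}
Fix $v_0\in\Sigma$. We apply Proposition \ref{prop:structure} to $\cH_\pi$, with $\Gamma=W_F$, $\Gamma_0=W_{v_0}$ and trivial $\chi$. Hypotheses (2) and (3) hold by Lemma \ref{lem:localglobal} and Theorem \ref{thm:xue}. For (1) we may assume that $\cZ$ acts trivially on $V$ and that $V$ extends to $\LG$. We then use Proposition \ref{prop:comparison} with $V_{v_0}=V$ and all other $V_v$ trivial. This gives the $\sigma$ and the $\fM_\sigma$, and there are none exactly when $\cH_\pi=0$. Each $\sigma$ is compatible with $\pi$ by Lemma \ref{lem:localglobal}.

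To see that $\sigma$ is continuous, let $L(\sigma,M)$ be a composition factor, let $U$ be a faithful representation of $\LG$, and let $V'\in\Rep(\Gh)$ contain $M$. By \eqref{eq:L}, the continuous representation $\cH_\pi((V'\otimes U^\vee)\otimes U)$ of $W_F$ has the subquotient $\Hom_{S_\sigma}(M,V'\otimes U^\vee\otimes U)$. This contains $\End_{S_\sigma}(U)$, on which $\gamma$ acts by composition with $\sigma(\gamma)$. So $\sigma$ is continuous, and it is almost everywhere unramified.

It remains to prove \eqref{eq:main}. Write $\rho=\boxtimes_v\rho_v$. Suppose first that $\rho$ is non-trivial on $\cZ$. Then the right-hand side is zero. So is the left-hand side, because a $\tau$ with $\rho\subset\delta(\tau,\pi_\Sigma)$ is not coherent.

Suppose now that $\rho$ is trivial on $\cZ$. Choose $V_v\in\Rep(\LG)$ containing $\rho_v$. Since $\cZ$ is central in $\LG$, we may assume that it acts on $V_v$ by a single character. It then acts trivially on $V=\bigotimes_vV_v$. By Lemma \ref{lem:irred}(2), there are $e_v\in E_v(V_v)$ such that $e_v(\phi_v)$ is a projector onto one copy of $\rho_v$. Let $e\in E_{W_F}(V)$ be the image of $\bigotimes_ve_v$. By Proposition \ref{prop:comparison} and \eqref{eq:localtrace},
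\[
\tr\big(e\mid\cH_\pi(V)\big)=\sum_{\tau\in\Pi}m(\tau\otimes\pi^\Sigma)\prod_{v\in\Sigma}[\delta(\tau_v,\pi_v):\rho_v].
\]
On the other hand, $e(\sigma)=\bigotimes_vg_ve_v(\phi_v)g_v^{-1}$ is a projector, and its image is isomorphic to $\rho|_{S_\sigma}$ as a representation of $S_\sigma$. By \eqref{eq:trace},
\[
\tr\big(e\mid\cH_\pi(V)\big)=\sum_\sigma\dim\Hom_{S_\sigma}(\fM_\sigma,\rho).
\]
These are the two sides of \eqref{eq:main}.
\end{proof}

\begin{corol}\label{corol:arthur}
Assume that $\delta(\pi_v,\pi_v)=\one$ for all $v\in\Sigma$. Then $\tau\mapsto\rho_\tau=\delta(\tau,\pi_\Sigma)$ is a bijection $\Pi\to\Irr(S_\phi)$, and for all coherent $\tau\in\Pi$
\[
m(\tau\otimes\pi^\Sigma)=\sum_\sigma\frac1{[S_\sigma:\cZ]}\sum_{s\in S_\sigma/\cZ}\tr(s\mid\fM_\sigma^\vee)\prod_{v\in\Sigma}\tr(s\mid\rho_{\tau_v}).
\]
\end{corol}

\begin{proof}
By Corollary \ref{corol:local}(2), the left-hand side of \eqref{eq:main} for $\rho=\rho_\tau$ has a single term.
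\end{proof}

\section{Transfer between inner forms}\label{sec:transfer}

In the first two subsections we keep the notation of Theorem \ref{thm:main}.

\subsection{Extended pure inner forms}
Let $\Pi_\bb$ be the set of members of $\Pi$ with index $\bb$.

\begin{thm}\label{thm:inner}
For every coherent $\bb$,
\[
\frac{1}{[S_\phi:\cZ_\Sigma]}\sum_{\tau\in\Pi_\bb}\dim\delta(\tau,\pi_\Sigma)\;m(\tau\otimes\pi^\Sigma)=\sum_\sigma\frac{\dim\fM_\sigma}{[S_\sigma:\cZ]}.
\]
Consequently, suppose that $\pi$ embeds in some $H^j(V)$, for instance that $\pi$ is cuspidal automorphic. Then for every coherent $\bb$ there is a $\tau\in\Pi_\bb$ with $m(\tau\otimes\pi^\Sigma)>0$.
\end{thm}

\begin{proof}
Multiply \eqref{eq:main} by $\dim\rho$ and sum over the $\rho$ on which $\cZ_\Sigma$ acts by $\kappa(\bb)$. By Proposition \ref{prop:delta}(1), the left-hand side becomes $\sum_{\tau\in\Pi_\bb}\dim\delta(\tau,\pi_\Sigma)\,m(\tau\otimes\pi^\Sigma)$. The right-hand side becomes
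\[
\sum_\sigma\dim\Hom_{S_\sigma}\big(\fM_\sigma,\Ind_{\cZ_\Sigma}^{S_\phi}\kappa(\bb)\big).
\]
By Lemma \ref{lem:irred}(1) we have $S_\sigma\cap\cZ_\Sigma=\cZ$ inside $S_\phi$, and $\kappa(\bb)$ is trivial on $\cZ$. By Mackey's formula, the restriction of the induced representation to $S_\sigma$ is a sum of $[S_\phi:\cZ_\Sigma]/[S_\sigma:\cZ]$ copies of the regular representation of $S_\sigma/\cZ$. This proves the identity. Its right-hand side is positive when the set of $\sigma$ is non-empty.
\end{proof}

\begin{rque}
Take $\Sigma=\{v\}$ and trivial $\bb$. The theorem says that a representation in the cohomology of shtukas with a supercuspidal parameter at $v$ becomes automorphic after its component at $v$ is changed within its packet.
\end{rque}

\subsection{Stable parameters}
Recall that $\pi$ is \emph{stable} if $S_\sigma=\cZ$ for every continuous $\sigma$ compatible with $\pi$.

\begin{thm}\label{thm:stable}
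If $\pi$ is stable, then for every coherent $\tau\in\Pi$
\[
m(\tau\otimes\pi^\Sigma)=\frac{\dim\delta(\pi_\Sigma,\tau)}{\dim\delta(\pi_\Sigma,\pi_\Sigma)}\;m(\pi).
\]
\end{thm}

\begin{proof}
Write $m(\tau)=m(\tau\otimes\pi^\Sigma)$ and $d(\tau)=\dim\delta(\pi_\Sigma,\tau)>0$. Let $\tau''\in\Pi$ be coherent with index $\bb''$, and choose $\beta\mapsto\bb''$. We apply Theorem \ref{thm:main} to the group $G_\beta$ and its representation $\tau''\otimes\pi^\Sigma$. Twisting by $\beta$ does not change the packet, the representations $\delta$ or the function $m$. The new representation has the same local parameters as $\pi$, so it is stable. Hence, for $\rho$ trivial on $\cZ$, the right-hand side of \eqref{eq:main} is $\dim\rho\cdot\sum_\sigma\dim\fM_\sigma$. The case $\rho=\one$ shows that $\sum_\sigma\dim\fM_\sigma=m(\tau'')$. Therefore
\[
\sum_{\tau'\in\Pi}[\delta(\tau',\tau''):\rho]\,m(\tau')=\dim\rho\cdot m(\tau'').
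\]
By Corollary \ref{corol:local}(1), applied at each place of $\Sigma$, the function $d$ satisfies the same equations. So the value of $h=m/d$ at $\tau''$ is an average, with positive weights, of its values at the $\tau'$ with $\rho\subset\delta(\tau',\tau'')$. All these $\tau'$ have the same index.

Fix a coherent $\bb$. Choose $\tau''$ in the finite set $\Pi_{\one}\cup\Pi_\bb$ at which $h$ is maximal, and let $\tau'$ be any element of this set. Take an irreducible $\rho\subset\delta(\tau',\tau'')$. It is trivial on $\cZ$, and the corresponding average involves $\tau'$ and only elements of $\Pi_{\one}\cup\Pi_\bb$. So $h(\tau')=h(\tau'')$. Thus $h$ is constant on this set, equal to $h(\pi_\Sigma)$.
\end{proof}

\subsection{Arbitrary inner forms}
To reach the inner forms that are not extended pure, we use the standard device of enlarging the center. We need the following theorem of Labesse and Schwermer \cite{LS19}, which holds over every global field. Let $G\subset\widetilde G$ be connected reductive groups with the same derived group. Then every cuspidal representation of $G(\A)$ occurs in the restriction of a cuspidal representation of $\widetilde G(\A)$, and the restriction of every cuspidal representation of $\widetilde G(\A)$ contains a cuspidal representation of $G(\A)$.

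\begin{thm}\label{thm:JL}
Let $c\in H^1(F,G_\ad)$ be trivial at all places outside the non-empty finite set $\Sigma$, and let $G'$ be the corresponding inner form. Let $\pi$ be a cuspidal automorphic representation of $G(\A)$ such that $\phi_v$ is supercuspidal for every $v\in\Sigma$. Then there are a cuspidal automorphic representation $\pi'$ of $G'(\A)$ and a trivialization of $c$ over $\A^\Sigma$ such that
\begin{enumerate}
\item $\pi'^{\,\Sigma}\cong\pi^\Sigma$ under the resulting isomorphism $G'(\A^\Sigma)\cong G(\A^\Sigma)$;
\item $\pi'_v$ has Fargues--Scholze parameter $\phi_v$ for every $v\in\Sigma$.
\end{enumerate}
\end{thm}

\begin{proof}
Embed the center $Z_G$ in a torus $T$ and put $\widetilde G=(G\times T)/Z_G$. This is a connected reductive group with center $T$ and adjoint group $G_\ad$, and it contains $G$. Let $\widetilde G'\supset G'$ be its twist by $c$. Choose a cuspidal representation $\widetilde\pi$ of $\widetilde G(\A)$ whose restriction contains $\pi$. The parameter $\widetilde\phi_v$ of $\widetilde\pi_v$ lifts $\phi_v$ by Section \ref{sec:FS}(2), so it is supercuspidal for $v\in\Sigma$. Twisting $\widetilde\pi$ and $\pi$ by a character that factors through the degree map of $\widetilde G$ does not affect the statement. So we may assume that $\widetilde\pi$ is trivial on the lattice $\Xi$ of $\widetilde G$.

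Since the center of $\widetilde G$ is a torus, there is an exact sequence
\[
0\to X_*(T)\to\pi_1(\widetilde G)\to\pi_1(G_\ad)\to0 .
\]
For $v\in\Sigma$, lift $\kappa(c_v)\in\pi_1(G_\ad)_{W_v}$ to $x_v\in\pi_1(\widetilde G)_{W_v}$. The class $c$ is global and is trivial outside $\Sigma$, so the $\kappa(c_v)$ have sum zero in $\pi_1(G_\ad)_{W_F}$. Hence the sum of the $x_v$ in $\pi_1(\widetilde G)_{W_F}$ comes from $X_*(T)$. After changing one $x_v$ by an element of $X_*(T)$, this sum is zero. The $x_v$ then define a coherent family $\bb$ for $\widetilde G$.

By Theorem \ref{thm:inner} there are $\beta\mapsto\bb$ and a cuspidal representation $\widetilde\pi'=\tau\otimes\widetilde\pi^\Sigma$ of $\widetilde G_\beta(\A)$ such that each $\tau_v$ has parameter $\widetilde\phi_v$. The image of $\beta$ in $B(F,G_\ad)_\basic=H^1(F,G_\ad)$ agrees with $c$ at every place. It therefore equals $c$, by the Hasse principle for adjoint groups \cite{Tha11}. So $\widetilde G_\beta\cong\widetilde G'$, and the identification of $\widetilde G'(\A^\Sigma)$ with $\widetilde G(\A^\Sigma)$ comes from a trivialization of $c$.

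Let $\pi'$ be a cuspidal representation of $G'(\A)$ contained in the restriction of $\widetilde\pi'$. It satisfies (2) by Section \ref{sec:FS}(2). Both $\pi'^{\,\Sigma}$ and $\pi^\Sigma$ are irreducible subrepresentations of the restriction of $\widetilde\pi^\Sigma$ to the normal subgroup $G(\A^\Sigma)$. As $\widetilde\pi^\Sigma$ is irreducible, it is the sum of the translates of $\pi^\Sigma$. So $\pi'^{\,\Sigma}$ is isomorphic to the conjugate of $\pi^\Sigma$ by some $g\in\widetilde G(\A^\Sigma)$. Changing the trivialization of $c$ by the image of $g$ in $G_\ad(\A^\Sigma)$ gives (1).
\end{proof}

\end{document}
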